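\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{\textnormal{(\theenumi)}}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\kk}{\Bbbk}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
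\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\title[Effective Kodaira vanishing in positive characteristic]
{Effective Kodaira vanishing with optimal constants in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask how positive a line bundle must be for the Kodaira vanishing theorem to hold in characteristic $p>0$.
M.~Raynaud showed that ampleness is not enough on surfaces, and W.~Haboush, N.~Lauritzen and A.~P.~Rao showed that very ampleness is not enough in higher dimensions.
Effective substitutes are known for surfaces and in low cohomological degrees.
In this paper we treat all dimensions and all degrees.
For a smooth projective $n$-fold $X$ with a very ample line bundle $L$, and for $i<n$, we prove that $H^i(X,M^{-1})=0$ whenever $M-c_i(K_X+(n+1)L)$ is ample, where $c_i=i/2$ for even $i$ and $c_i=(i-1)/2+1/p$ for odd $i$.
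The constant $c_i$ is optimal for every $p$ and all $0<i<n$.
The examples showing this are infinitesimal quotients of complete intersections.
They include smooth surfaces in $\PP^5$ on which Kodaira vanishing fails for the hyperplane bundle and for arbitrarily high powers of it.
\end{abstract}

\maketitle

\section{Introduction}

In characteristic zero, the Kodaira vanishing theorem gives $H^i(X,M^{-1})=0$ for an ample line bundle $M$ on a smooth projective variety $X$ and for $i<\dim X$.
M.~Raynaud \cite{Ra} found counterexamples on surfaces in every characteristic $p>0$, and asked what happens for very ample line bundles.
Very ample counterexamples of higher dimension were given by W.~Haboush and N.~Lauritzen \cite{HL}, Lauritzen and A.~P.~Rao \cite{LR}, and B.~Totaro \cite{To}.
On surfaces, Y.~Zhang \cite{Zh} showed that vanishing can fail for arbitrarily high powers of an ample line bundle; we know of no earlier very ample counterexample on a smooth surface.

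This leaves the problem of finding the vanishing theorem that does hold for sufficiently positive line bundles in characteristic $p$ (see A.~Langer's survey \cite{La2}).
The theorem of P.~Deligne, L.~Illusie and Raynaud \cite{DI} requires a lifting modulo $p^2$.
The theorem of T.~Fujita \cite{Fuj} applies to every $X$, but gives no explicit bound.
For surfaces, effective results were obtained by N.~I.~Shepherd-Barron \cite{SB} and by G.~Di~Cerbo and A.~Fanelli \cite{DF}.
In higher dimensions, $H^1$ is governed by exact differentials (H.~Tango \cite{Ta}, S.~Mukai \cite{Mu}), and Langer \cite[\S10]{La1} gave effective bounds for $H^1$ and $H^2$ in terms of a globally generated twist of the tangent bundle.

In this paper, we solve the effective problem for varieties with a very ample polarization, and determine the exact multiple of the canonical bundle that is needed in each degree.
We work over an algebraically closed field $\kk$ of characteristic $p>0$, and set
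\begin{equation}\label{eq:c}
c_i:=
\begin{cases}
i/2 & \text{if $i$ is even},\\
(i-1)/2+1/p & \text{if $i$ is odd}.
\end{cases}
\end{equation}

\begin{thm}\label{thm:main}
Let $i$ and $n$ be integers with $0<i<n$.
\begin{enumerate}
\item Let $X$ be a smooth projective variety of dimension $n$, and let $L$ be a very ample line bundle on $X$.
If $M$ is a line bundle such that $M-c_i(K_X+(n+1)L)$ is ample, then $H^i(X,M^{-1})=0$.
\item For any real numbers $c<c_i$ and $b$, there are a smooth projective $n$-fold $X\subset\PP^{2n+1}$ and a positive multiple $M$ of $L=\sO_X(1)$ such that $M-cK_X-bL$ is ample and $H^i(X,M^{-1})\neq0$.
\end{enumerate}
\end{thm}

The case $i=1$ of (a) follows easily from the work of Tango and Mukai, and we do not claim it as new.
The theorem has the following consequences. The first is an effective form of Fujita's theorem.

\begin{cor}\label{cor:fujita}
Let $n\geq2$ and $h=\lfloor n/2\rfloor$.
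For a smooth projective $n$-fold $X$, a very ample line bundle $L$ and a nef line bundle $N$, we have
\[
H^j\bigl(X,\ (h+1)K_X+(h(n+1)+1)L+N\bigr)=0\qquad\text{for all } j>0.
\]
In every characteristic $p>0$, this becomes false if the coefficient of $K_X$ is replaced by a smaller integer, whichever constant is taken as the coefficient of $L$.
\end{cor}

\begin{cor}\label{cor:surface}
For every $p$ and every integer $k\geq1$, there is a smooth projective surface $X\subset\PP^5$ with $H^1(X,\sO_X(-j))\neq0$ for all $0\leq j\leq k$.
\end{cor}

The plan of the paper is the following.
In \S\ref{sec:prelim}, we express the sheaves $\Omega^a$ through exterior powers of one globally generated bundle.
In \S\ref{sec:reduct}, we give two reductions.
One replaces a bundle by its Frobenius pull-back, using the Cartier isomorphism as in \cite{DI}.
The other removes an exterior power by passing to a resolution of a degeneracy divisor, using Kempf's method \cite[Ch.~5]{We}.
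In \S\ref{sec:ind}, we alternate them to prove a vanishing theorem for products of exterior powers (Proposition~\ref{prop:van}), which contains Theorem~\ref{thm:main}(a).
In \S\ref{sec:constr}, we take a complete intersection whose equations are invariant under a non-linear action of the group scheme $\alpha_q$, and embed its quotient in $\PP^{2n+1}$.
In \S\ref{sec:cohom}, we find the cohomology of $\alpha_q$ inside that of the quotient.
Its weights are proportional to the numbers $c_i$, and Theorem~\ref{thm:main}(b) follows.

\section{Frobenius pull-backs and exterior powers}

\subsection{Preliminaries}\label{sec:prelim}

Line bundles are often written additively, and pull-backs of bundles under projections and inclusions are denoted by the same letters.
We write $F$ for the absolute Frobenius morphism, $\Gamma^j$ for divided powers, and $H^i$ for the hypercohomology of a complex.
Thus $E[-a]$ is the bundle $E$ placed in degree $a$.
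We define $c_i$ by \eqref{eq:c} for all integers $i$. Since $p\geq2$, we have
\begin{equation}\label{eq:crec}
c_0=0,\qquad c_{i+2}=c_i+1,\qquad c_{i+1}\geq c_i+1/p.
\end{equation}

We use Fujita's theorem \cite{Fuj} in this form: if $M$ is ample on a smooth projective variety $Y$, then there is $m_0$ such that $H^j(Y,K_Y+mM+N)=0$ for all $j>0$, all $m\geq m_0$ and all nef line bundles $N$.

An exact sequence $0\to E'\to E\to E''\to0$ of vector bundles induces, in any characteristic, exact sequences
\begin{gather}
0\to\Gamma^aE'\to\Gamma^{a-1}E'\otimes E\to\dots\to E'\otimes\ext^{a-1}E\to\ext^aE\to\ext^aE''\to0,\label{eq:left}\\
0\to\Gamma^aE'\to\Gamma^aE\to\Gamma^{a-1}E\otimes E''\to\dots\to\ext^aE''\to0.\label{eq:right}
\end{gather}
They are the duals of the two Koszul sequences that end in $\Sym^a(E'^\vee)$.

Let $Y$ be a smooth projective variety, and let $H$ be a vector bundle on $Y$.
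We denote by $\sC(H)$ the smallest class of objects of the bounded derived category of $Y$ that is closed under isomorphisms, extensions and direct summands, and contains the \emph{generators}
\begin{equation}\label{eq:gen}
N^{-1}\otimes\ext^bH[-b-t]\qquad(N\text{ a nef line bundle},\ b\geq0,\ t\geq0).
\end{equation}
We say that $H$ \emph{controls} $Y$ if $\Omega_Y^a[-a]\in\sC(H)$ for every $a\geq0$.

\begin{rem}\label{rem:C}
The class $\sC(H)$ is stable under the shift $[-1]$ and under twisting by the inverse of a nef line bundle, and its pull-back by a morphism $f$ lies in $\sC(f^*H)$.
A bounded complex $E^\bullet$ belongs to $\sC(H)$ if each $E^l[-l]$ does.
Since $\ext^bH\otimes\ext^{b'}H'$ is a direct summand of $\ext^{b+b'}(H\oplus H')$, we have
\[
\sC(H)\otimes\sC(H')\subset\sC(H\oplus H').
\]
Finally, let $V$ be a shifted vector bundle. If $H^i(V\otimes C)=0$ for all generators $C$, then the same holds for all $C\in\sC(H)$.
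\end{rem}

\begin{lem}\label{lem:control}
Let $Y$ be a smooth projective variety of dimension $n$.
\begin{enumerate}
\item Let $L$ be very ample. The bundle $\sP^1(L)$ of first-order principal parts is globally generated, has determinant $K_Y+(n+1)L$, and controls $Y$.
\item If $H$ controls $Y$, then $H\oplus\sO^{\oplus r}$ controls $Y\times\PP^{r-1}$.
\item Assume that $H$ controls $Y$.
Let $G$ be a globally generated bundle of rank $r$, and let $N$ be a nef line bundle.
Let $D$ be the zero scheme of a section of $G\otimes N$, and assume that $D$ is smooth of pure codimension $r$.
Then there is a globally generated bundle $Q$ on $Y$ with $\det Q=\det G$ such that $H\oplus Q$ controls each component of $D$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The map $H^0(L)\otimes\sO_Y\to\sP^1(L)$ is surjective because $L$ is very ample.
The sequence $0\to\Omega^1_Y\otimes L\to\sP^1(L)\to L\to0$ gives the determinant, and also exact sequences
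\[
0\to\Omega_Y^a\to L^{-a}\otimes\ext^a\sP^1(L)\to\Omega_Y^{a-1}\to0.
\]
Hence $\Omega_Y^a[-a]$ is an extension of a generator by $\Omega_Y^{a-1}[-a-1]$, and we conclude by induction on $a$.

(b) On $\PP^{r-1}$ we have $\sP^1(\sO(1))\simeq\sO^{\oplus r}$. The assertion follows from (a) and Remark~\ref{rem:C}.

(c) Dualizing a surjection $\sO^{\oplus m}\to G$, we get an exact sequence $0\to G^\vee\to\sO^{\oplus m}\to Q\to0$, where $Q$ is globally generated and $\det Q=\det G$.
By \eqref{eq:right}, $\Gamma^jG^\vee$ is quasi-isomorphic to a complex whose term of degree $b$ is a sum of copies of $\ext^bQ$.
Thus $\Gamma^jG^\vee\in\sC(Q)$.
Next apply \eqref{eq:left} to the conormal sequence
\[
0\to (G^\vee\otimes N^{-1})|_D\to\Omega^1_Y|_D\to\Omega_D^1\to0.
\]
It shows that $\Omega_D^a[-a]$ is quasi-isomorphic to a complex whose term of degree $a-j$ is the restriction of $N^{-j}\otimes\Gamma^jG^\vee\otimes\Omega_Y^{a-j}$, for $0\leq j\leq a$.
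By Remark~\ref{rem:C}, this complex lies in $\sC((H\oplus Q)|_D)$.
\end{proof}

\subsection{Two reductions}\label{sec:reduct}

In this subsection, $Y$ is a smooth projective variety of dimension $n\geq1$, and $V$ is a shifted vector bundle on $Y$.

\begin{lem}\label{lem:cartier}
Assume that
\begin{align*}
H^i(Y,F^*V\otimes\Omega_Y^a[-a])&=0\quad\text{for all }a\geq0,\\
H^{i-1}(Y,V\otimes\Omega_Y^a[-a])&=0\quad\text{for all }a\geq1.
\end{align*}
Then $H^i(Y,V)=0$.
\end{lem}

\begin{proof}
The complex $R:=F_*\Omega_Y^\bullet$ is $\sO_Y$-linear, and its $a$-th cohomology sheaf is $\Omega_Y^a$ by the Cartier isomorphism \cite[Theorem~1.2]{DI}.
The triangle $\sO_Y\to R\to\tau_{\geq1}R$ gives an exact sequence
\[
H^{i-1}(V\otimes\tau_{\geq1}R)\to H^i(V)\to H^i(V\otimes R).
\]
Filtering $\tau_{\geq1}R$ by its cohomology sheaves, we see that the left group is zero by the second assumption.
Filtering $R$ by its terms and using the projection formula, we see that the right group is zero by the first assumption.
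\end{proof}

\begin{lem}\label{lem:kempf}
Let $G$ be a bundle of rank $r\geq1$ which is the tensor product of a globally generated bundle and a very ample line bundle.
Set $Z:=Y\times\PP^{r-1}$ and $\xi:=\sO_{\PP^{r-1}}(1)$.
Then the zero scheme $D\subset Z$ of a general section of $G\otimes\xi$ is empty or smooth of pure dimension $n-1$.
Moreover, let $1\leq b\leq r$, and assume that
\begin{gather*}
H^{i-1}(Y,V\otimes\ext^jG[-j])=0\quad\text{for }0\leq j<b,\\
H^{i-1}(D,V\otimes\det G\otimes\xi^{-b})=0.
\end{gather*}
Then $H^i(Y,V\otimes\ext^bG[-b])=0$.
\end{lem}

\begin{proof}
The bundle $G\otimes\xi$ on $Z$ is again a globally generated bundle times a very ample line bundle, so its global sections generate $1$-jets at every point.
For $z\in Z$, the sections that vanish at $z$ and have non-surjective differential there form a subset of codimension $r+(\dim Z-r+1)>\dim Z$.
This proves the first assertion.

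Twisting the Koszul resolution of $\sO_D$, we find that $(V\otimes\det G\otimes\xi^{-b})|_D$ is a successive extension of the objects
\[
T_j:=V\otimes\ext^jG\otimes\xi^{\,j-r-b}[r-j]\qquad(0\leq j\leq r).
\]
More precisely, there is a triangle
\[
T_{\geq b}\to (V\otimes\det G\otimes\xi^{-b})|_D\to T_{<b},
\]
where $T_{\geq b}$ and $T_{<b}$ are built from the $T_j$ with $j\geq b$ and $j<b$, respectively.
Since $j-r-b<0$, the K\"unneth formula gives
\[
H^{l}(Z,T_j)=H^{l+1}(Y,V\otimes\ext^jG[-j])\otimes H^{r-1}(\PP^{r-1},\xi^{\,j-r-b}).
\]
The last factor is zero for $j>b$, and is one-dimensional for $j=b$.
Hence $H^{i-1}(T_{\geq b})\simeq H^i(Y,V\otimes\ext^bG[-b])$.
The first assumption gives $H^{i-2}(T_{<b})=0$.
Therefore $H^{i-1}(T_{\geq b})$ injects into $H^{i-1}(D,V\otimes\det G\otimes\xi^{-b})$, which is zero.
\end{proof}

\subsection{Vanishing for products of exterior powers}\label{sec:ind}

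Lemma~\ref{lem:cartier} introduces new tensor factors, and Lemma~\ref{lem:kempf} changes the variety.
We therefore prove a statement that allows for both.

\begin{prop}\label{prop:van}
Let $Y$ be a smooth projective variety of dimension $n$, controlled by a globally generated bundle $H$.
Let $G_1,\dots,G_s$ $(s\geq0)$ be globally generated bundles, and let $b_1,\dots,b_s\geq1$.
Let $\Pi$ be a line bundle such that $\Pi-\det H$ and all $\Pi-\det G_j$ are nef.
Let $i<n$, and let $M$ be a line bundle such that
\[
\Delta:=M-\sum_{j=1}^s\det G_j-c_{i-s}\Pi
\]
is ample. Then $H^i(Y,V)=0$ for
\[
V:=M^{-1}\otimes\bigotimes_{j=1}^s\ext^{b_j}G_j[-b_j].
\]
\end{prop}

\begin{proof}
Denote by $(i,s)$ the assertion for given $i$ and $s$, and for all choices of the other data, including $Y$.
It is trivial for $s>i$, since $V$ is concentrated in a degree $\geq s$.
We use ascending induction on $i$ and, for fixed $i$, descending induction on $s$.
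Thus let $0\leq s\leq i<n$, and assume $(i,s+1)$ and all $(i',s')$ with $i'<i$.

Note that $\Pi$ is nef.
The hypotheses are preserved if we add a nef line bundle to $M$.
They are also preserved if we replace $(M,G_j,\Pi)$ by $(pM,F^*G_j,p\Pi)$ and keep $H$; this replaces $V$ by $F^*V$.
For $e\geq0$, consider the statement
\[
(*)_e\qquad H^i(Y,F^{e*}V\otimes N^{-1})=0\quad\text{for every nef line bundle }N.
\]
We show that $(*)_{e+1}$ implies $(*)_e$, and that $(*)_e$ holds for large $e$.

\smallskip
\emph{Step 1: $(*)_{e+1}$ implies $(*)_e$.}
By the two observations above, it is enough to deduce $H^i(V)=0$ from $(*)_1$.
By Lemma~\ref{lem:cartier} and Remark~\ref{rem:C}, it suffices to show
\[
H^{i-1}(V\otimes C)=0\quad\text{and}\quad H^i(F^*V\otimes C)=0
\]
for each generator $C=N^{-1}\otimes\ext^bH[-b-t]$.

Consider the first group.
If $b=0$, it vanishes by $(i-1-t,s)$, since $c_{i-1-t-s}\leq c_{i-s}$.
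If $b\geq1$, we apply $(i-1-t,s+1)$ with $G_{s+1}=H$.
The divisor that has to be ample is
\[
\Delta+N+(\Pi-\det H)+(c_{i-s}-c_{i-s-2-t}-1)\Pi,
\]
and the last coefficient is non-negative by \eqref{eq:crec}.

Consider the second group, for which we use $p\Pi$ in place of $\Pi$.
If $b=t=0$, it vanishes by $(*)_1$.
If $b=0$ and $t\geq1$, it vanishes by $(i-t,s)$.
If $b\geq1$, we apply $(i-t,s+1)$ with $G_{s+1}=H$.
The divisor that has to be ample is
\[
p\Delta+N+(\Pi-\det H)+\bigl(p(c_{i-s}-c_{i-s-1-t})-1\bigr)\Pi,
\]
and the last coefficient is again non-negative by \eqref{eq:crec}.

\smallskip
\emph{Step 2: $(*)_e$ holds for large $e$ if $s=0$.}
Here $M=\Delta+c_i\Pi$ is ample, and the group in $(*)_e$ is dual to $H^{n-i}(Y,K_Y+p^eM+N)$.
Since $n-i>0$, Fujita's theorem applies.

\smallskip
\emph{Step 3: $(*)_e$ holds for large $e$ if $s\geq1$.}
Let $r$ be the rank of $G_s$, and put $b:=b_s$.
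We can assume $b\leq r$, since otherwise $V=0$.
Fix a very ample line bundle $L$ on $Y$.
For $q=p^e$ and a nef line bundle $N$, set
\begin{gather*}
G':=F^{e*}G_s\otimes L,\qquad M':=qM+N+bL,\qquad \Pi':=q\Pi+rL+\det H,\\
V':=M'^{-1}\otimes\bigotimes_{j<s}\ext^{b_j}F^{e*}G_j[-b_j].
\end{gather*}
Then $F^{e*}V\otimes N^{-1}=V'\otimes\ext^bG'[-b]$, and $\det G'=q\det G_s+rL$.
The line bundles
\begin{equation}\label{eq:Pi}
\Pi'-\det H-\det G'\qquad\text{and}\qquad \Pi'-q\det G_j\quad(j<s)
\end{equation}
are nef. In addition, the divisor
\begin{align*}
\Delta'&:=M'-\sum_{j<s}q\det G_j-\det G'-c_{i-s}\Pi'\\
&\phantom{:}=q\Delta+N+(b-r)L-c_{i-s}(rL+\det H)
\end{align*}
is ample for all nef $N$ once $e$ is large. Fix such an $e$.
We check the assumptions of Lemma~\ref{lem:kempf} for $V'$ and $G'$, using $\Pi'$ in place of $\Pi$.

We have $H^{i-1}(Y,V')=0$ by $(i-1,s-1)$, since $\Delta'+\det G'$ is ample.
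For $1\leq j<b$, we have $H^{i-1}(Y,V'\otimes\ext^jG'[-j])=0$ by $(i-1,s)$, since $\Delta'+(c_{i-s}-c_{i-1-s})\Pi'$ is ample.

It remains to treat $D\subset Y\times\PP^{r-1}$.
By Lemma~\ref{lem:control}(b) and (c), each component of $D$ is controlled by a globally generated bundle with determinant $\det H+\det G'$.
By \eqref{eq:Pi}, the line bundle $\Pi'|_D$ satisfies the required nefness conditions.
We apply $(i-1,s-1)$ to each component, with the line bundle $M'-\det G'+b\xi$ in place of $M$.
This is allowed because $i-1<n-1$, and because
\[
(M'-\det G'+b\xi)-\sum_{j<s}q\det G_j-c_{i-s}\Pi'=\Delta'+b\xi
\]
is ample on $Y\times\PP^{r-1}$.
Hence $H^{i-1}(D,V'\otimes\det G'\otimes\xi^{-b})=0$, and Lemma~\ref{lem:kempf} gives $(*)_e$.

\smallskip
The three steps prove $(*)_0$. Taking $N$ trivial completes the induction.
\end{proof}

Besides Kodaira vanishing, we obtain a version of the Akizuki--Nakano theorem.

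\begin{cor}\label{cor:nakano}
Let $X$ be a smooth projective $n$-fold, let $L$ be very ample, and set $P:=K_X+(n+1)L$.
Let $M$ be a line bundle, and let $i\geq0$.
\begin{enumerate}
\item If $i<n$ and $M-c_iP$ is ample, then $H^i(X,M^{-1})=0$.
\item If $a\geq1$, $a+i<n$ and $M-c_{a+i+1}P$ is ample, then $H^i(X,\Omega_X^a\otimes M^{-1})=0$.
\end{enumerate}
\end{cor}

\begin{proof}
Take $H=\sP^1(L)$ and $\Pi=P$, as Lemma~\ref{lem:control}(a) permits.
Then (a) is the case $s=0$ of Proposition~\ref{prop:van}.
For (b), it suffices to show $H^{a+i}(M^{-1}\otimes C)=0$ for the generators $C$ in \eqref{eq:gen}.
This is the case $s=0$ when $b=0$.
When $b\geq1$, it is the case $s=1$ with $G_1=H$, since $1+c_{a+i-t-1}\leq c_{a+i+1}$.
\end{proof}

\section{Infinitesimal quotients of complete intersections}

The aim of this section is the following statement.

\begin{prop}\label{prop:ex}
Let $n\geq2$ and $w\geq1$ be integers, and let $q=p^e\geq w+2$.
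Then there is a smooth projective $n$-fold $X\subset\PP^{2n+1}$ such that, with $L=\sO_X(1)$,
\[
K_X+(n+1)L=(q-1)(w+3n+3)L,
\]
and $H^i(X,\sO_X(-c_iwq))\neq0$ for every $0<i<n$.
\end{prop}

Our construction is a variant of the Godeaux--Serre construction \cite{Se}; see \cite{ABM} for its use with infinitesimal group schemes.
Complete intersections cut out by forms in the kernel of a derivation were studied by K.~Furukawa \cite{Fur}, for the derivation $\partial/\partial z_0$ of degree $-1$.
Here we use derivations of large positive degree, and it is the quotient that we require to be smooth.

\subsection{Invariant equations}\label{sec:constr}

Set $m:=2n+1$, and let $S:=\kk[u_0,\dots,u_m,y_0,\dots,y_m]$, with all variables of degree one.
The additive group acts on $S$ by
\[
u_j\mapsto u_j,\qquad y_j\mapsto y_j+\tau u_j^{w+1}.
\]
Write the transform of $g\in S$ as $\sum_l\tau^l\partial^{(l)}g$.
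The operator $\partial^{(l)}$ raises degrees by $lw$, and $\partial^{(l)}\partial^{(l')}=\binom{l+l'}{l}\partial^{(l+l')}$.
Hence the $\partial^{(l)}$ with $0\leq l<q$ form a basis of a graded algebra
\begin{equation}\label{eq:Lambda}
\Lambda=\kk[\theta_0,\dots,\theta_{e-1}]/(\theta_0^p,\dots,\theta_{e-1}^p),
\end{equation}
where $\theta_s=\partial^{(p^s)}$ has degree $wp^s$.
This is the distribution algebra of $\alpha_q$.
We call an element \emph{invariant} if $\partial^{(l)}$ kills it for all $0<l<q$.
By the Leibniz rule, multiplication by an invariant element commutes with $\Lambda$.
The elements
\[
u_j,\qquad y_j^q,\qquad h_{jj'}:=u_j^{w+1}y_{j'}-u_{j'}^{w+1}y_j
\]
are invariant.

Fix $j$. The ring $S_j:=S[u_j^{-1}]$ is a polynomial ring over $\kk[u_0,\dots,u_m,u_j^{-1}]$ in $y_j$ and the $h_{jj'}$ with $j'\neq j$.
It is therefore free, with basis $1,y_j,\dots,y_j^{q-1}$, over the subring
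\[
B_j:=\kk[u_0,\dots,u_m,u_j^{-1}]\,[\,y_j^q,\ h_{jj'}\ (j'\neq j)\,].
\]
Since $\binom{q-1}{l}\equiv(-1)^l\pmod p$, we have
\[
\partial^{(l)}y_j^{q-1}=(-1)^lu_j^{(w+1)l}y_j^{q-1-l}\qquad(0\leq l<q).
\]
Consequently,
\begin{equation}\label{eq:free}
S_j\text{ is free of rank one over }B_j\otimes\Lambda,\text{ with generator }y_j^{q-1}.
\end{equation}
In particular, $B_j$ is the ring of invariants of $S_j$.

Taking invariants commutes with inverting $u_{j'}$.
Hence the schemes $W_j:=\Spec(B_j)_0\simeq\A^{2m+1}$ glue to a smooth variety $W$.
It carries an affine morphism
\[
\rho=(u_0:\dots:u_m)\colon W\to\PP^m
\]
with fibers $\A^{m+1}$. Set $\sO_W(t):=\rho^*\sO(t)$, so that $H^0(W_j,\sO_W(t))=(B_j)_t$.
Let $U\subset\PP^{2m+1}$ be the complement of the linear space $(u_0=\dots=u_m=0)$.
The inclusions $B_j\subset S_j$ define a finite flat bijective morphism $\pi\colon U\to W$.

Let $\Sigma\subset S$ be the space of invariant forms of degree $q$ spanned by the monomials of degree $q$ in the $u_j$, the forms $y_j^q$, and the products of the $h_{jj'}$ with the monomials of degree $q-w-2$ in the $u_j$.

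\begin{lem}\label{lem:W}
The linear system $\Sigma\subset H^0(W,\sO_W(q))$ defines an immersion of $W$ into a projective space.
Moreover, $\omega_W\simeq\sO_W((q-1)w-2m-2)$.
\end{lem}

\begin{proof}
The section $u_j^q\in\Sigma$ is non-zero exactly on $W_j$.
The ratios of $u_j^{q-1}u_{j'}$, $u_j^{q-w-2}h_{jj'}$ and $y_j^q$ to $u_j^q$ are the coordinates of $W_j$.
This gives the first assertion.

The operator $\partial^{(q-1)}$ defines an $\sO_W$-linear map $\pi_*\sO_U\to\sO_W((q-1)w)$.
Over $W_j$, the algebra $\pi_*\sO_U$ is obtained by adjoining the $q$-th root $y_j/u_j$ of a coordinate, and the map extracts the coefficient of $(y_j/u_j)^{q-1}$, up to a unit.
Hence it generates $\mathscr{H}om(\pi_*\sO_U,\sO_W((q-1)w))$ as a $\pi_*\sO_U$-module.
Duality for the finite morphism $\pi$ now gives
\[
\pi^*\omega_W\simeq\omega_U((q-1)w)=\sO_U((q-1)w-2m-2).
\]
The complement of the affine space $W_0$ in $W$ is the prime divisor $(u_0=0)$, so $\Pic W$ is generated by $\sO_W(1)$.
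Since $\sO_U(1)$ has infinite order in $\Pic U$, the formula for $\omega_W$ follows.
\end{proof}

Set $r:=2m+1-n=3n+3$, and choose general members $g_1,\dots,g_r\in\Sigma$.
Let $\tilde X\subset\PP^{2m+1}$ and $X\subset W$ be their zero schemes.

\begin{lem}\label{lem:X}
The scheme $\tilde X$ is an $n$-dimensional complete intersection contained in $U$, and $X$ is a smooth projective variety of dimension $n$.
The morphism $\rho$ embeds $X$ in $\PP^{m}=\PP^{2n+1}$, and
\[
\omega_X\simeq\sO_X\bigl((q-1)(w+3n+3)-n-1\bigr).
\]
\end{lem}

\begin{proof}
The system $\Sigma$ has no base points on $\PP^{2m+1}$, since it contains all $u_j^q$ and $y_j^q$.
Hence $\tilde X$ is a complete intersection of dimension $n$; in particular, it is connected.
As $r>m$, it misses the $m$-dimensional linear space $\PP^{2m+1}\setminus U$.
Thus $\tilde X=\pi^{-1}(X)$ as schemes, and $X$ is proper and connected.
By Lemma~\ref{lem:W} and Bertini's theorem, $X$ is smooth of dimension $n$.

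By the same lemma, a subscheme of $W$ of length two imposes $2r=6n+6$ independent conditions on $(g_1,\dots,g_r)$.
The subschemes of length two that lie in fibers of $\rho$ form a family of dimension $m+2(m+1)=6n+5$.
Hence $X$ contains none of them, and the proper morphism $\rho|_X$ is a closed embedding.
Finally, adjunction gives $\omega_X\simeq\sO_X(rq+(q-1)w-2m-2)$, which is the stated formula.
\end{proof}

\subsection{Cohomology of the quotient}\label{sec:cohom}

Let $A:=S/(g_1,\dots,g_r)$.
Since the equations are invariant, $A$ is a graded $\Lambda$-module.
We regard $\kk$ as a $\Lambda$-module concentrated in degree zero.

\begin{lem}\label{lem:ext}
For all $i<n$ and all integers $t$, we have
\[
H^i(X,\sO_X(t))\simeq\Ext^i_\Lambda(\kk,A)_t.
\]
\end{lem}

\begin{proof}
Set $\sA_d:=\pi_*\sO_{\tilde X}(d)$ and $\sA:=\bigoplus_d\sA_d$.
Since $\tilde X$ is a complete intersection of positive dimension $n$, we have
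\begin{equation}\label{eq:acm}
H^0(X,\sA_d)=A_d,\qquad H^l(X,\sA_d)=0\quad(0<l<n)
\end{equation}
for all $d$; see \cite[III, Ex.~5.5]{Ha}.
Let $R_\bullet\to\kk$ be the minimal graded free resolution over $\Lambda$, and set
\[
\sK^\bullet:=\Hom_\Lambda(R_\bullet,\sA)_t.
\]
This is a complex of $\sO_X$-modules, and each term is a finite sum of sheaves $\sA_d$.

Put $\bar B_j:=B_j/(g_1,\dots,g_r)$.
By \eqref{eq:free}, the module of sections of $\sA$ on the affine open set $X\cap W_j$ is free of rank one over $\bar B_j\otimes\Lambda$.
The algebra \eqref{eq:Lambda} is self-injective, with socle spanned by $\partial^{(q-1)}$.
Hence this module has no higher $\Ext_\Lambda(\kk,-)$, and its invariants are $\bar B_j$.
It follows that $\sK^\bullet$ is a resolution of $\sO_X(t)$.
By \eqref{eq:acm}, the hypercohomology spectral sequence identifies $H^i(X,\sO_X(t))$, for $i<n$, with the $i$-th cohomology of
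$H^0(X,\sK^\bullet)=\Hom_\Lambda(R_\bullet,A)_t$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ex}]
We take $X$ as in Lemma~\ref{lem:X}; only the non-vanishing remains to be shown.
The operators $\theta_s$ kill the constants and raise degrees.
Hence $A=\kk\oplus A_{>0}$ as a graded $\Lambda$-module.
By Lemma~\ref{lem:ext}, the group $H^i(X,\sO_X(t))$ contains
\[
\Ext^i_\Lambda(\kk,\kk)_t=\Hom_\Lambda(R_i,\kk)_t
\]
for $i<n$. This is non-zero if $R_i$ has a basis element of degree $-t$.

The resolution $R_\bullet$ is the tensor product of the minimal resolutions of $\kk$ over the factors $\kk[\theta_s]/(\theta_s^p)$ of $\Lambda$.
For the factor $s=e-1$, the differentials are alternately $\theta_{e-1}$ and $\theta_{e-1}^{p-1}$, and $\deg\theta_{e-1}=wq/p$.
Its terms of homological degrees $2b$ and $2b+1$ are therefore generated in degrees $bwq$ and $bwq+wq/p$, respectively.
Thus $R_i$ has a basis element of degree $c_iwq$.
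\end{proof}

Combining the examples with the vanishing theorem, we also get counterexamples for pluricanonical bundles.

\begin{ex}
For every $\mu\geq2$, there is a smooth projective variety $X$ of dimension $2\mu$ such that $K_X$ is very ample and $H^1(X,\mu K_X)\neq0$.

To see this, set $\nu:=\mu-1$, $i:=2\nu+1$ and $\beta:=3(i+2)+3$.
Choose a multiple $w$ of $\nu$ with $w>p\nu(c_i+1)\beta$, and a power $q\geq w+2$ of $p$.
Let $Y$ be the variety of dimension $i+2$ given by Proposition~\ref{prop:ex}.
Write $K_Y=\kappa L$, where $\kappa<(w+\beta)q$.
The integer $k:=c_iwq=\nu wq+wq/p$ is divisible by $\nu$, and $d:=k/\nu-\kappa$ satisfies $d>c_i\beta q$.
Hence $k+d>c_i(w+\beta)q$, and Corollary~\ref{cor:nakano}(a) gives $H^i(Y,\sO_Y(-k-d))=0$.
For a smooth member $X\in|dL|$, the non-zero group $H^i(Y,\sO_Y(-k))$ therefore injects into $H^i(X,\sO_X(-k))$.
Since $K_X=(k/\nu)L$, the latter group is dual to $H^1(X,\mu K_X)$.
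\end{ex}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assertion (a) is Corollary~\ref{cor:nakano}(a).
For (b), apply Proposition~\ref{prop:ex} with $w=q-2$, and set $M:=c_iq(q-2)L$.
Then $H^i(X,M^{-1})\neq0$ and $K_X=(q^2+3nq-4n-2)L$.
Hence
\[
M-cK_X-bL=\bigl((c_i-c)q^2+O(q)\bigr)L,
\]
which is ample for large $q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fujita}]
The line bundle $P=K_X+(n+1)L$ is nef by Lemma~\ref{lem:control}(a), and $c_i\leq h$ for all $i<n$.
Thus Corollary~\ref{cor:nakano}(a) applies to $M=hP+L+N$ in every degree $0\leq i<n$.
Serre duality gives the stated vanishing.

Now let $a\leq h$ and $b$ be integers.
Since $a-1<c_{n-1}$, Theorem~\ref{thm:main}(b) provides $X$, $L$ and $M$ such that $N:=M-(a-1)K_X-bL$ is ample and $H^{n-1}(X,M^{-1})\neq0$.
By duality, $H^1(X,aK_X+bL+N)\neq0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:surface}]
Take $X\subset\PP^5$ as in Proposition~\ref{prop:ex} with $n=2$ and $wq/p\geq k$.
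Then $H^1(X,\sO_X(-wq/p))\neq0$.
Let $C\subset X$ be a smooth connected hyperplane section.
For $t\leq0$, the restriction map $H^0(X,\sO_X(t))\to H^0(C,\sO_C(t))$ is surjective.
Hence $H^1(X,\sO_X(t-1))\to H^1(X,\sO_X(t))$ is injective for $t\leq0$, and the assertion follows.
\end{proof}

\end{document}
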